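\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Prb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\D}{\mathbf D}

\title{Robust thresholds for all chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Joos, Lang and Sanhueza-Matamala proved that random sparsifications of locally Hamilton connected hypergraphs contain spanning chains, provided that the chains are suitably balanced. We remove this restriction and determine the power of the logarithm in the required probability. In particular, we find the threshold of every spanning chain in the binomial random hypergraph up to a constant factor.

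For perfect tilings, this proves the conjecture of Johansson, Kahn and Vu for all graphs and hypergraphs. For graphs, the same probability suffices in every host above the minimum degree threshold for perfect tilings.
\end{abstract}

\maketitle

\section{Introduction}

When does a random graph contain a given spanning subgraph? The resolution of the Kahn--Kalai conjecture~\cite{FKNP,PP} answers this up to a logarithmic factor, but does not say which power of the logarithm is needed. Even for perfect tilings, this is the subject of a conjecture of Johansson, Kahn and Vu~\cite{JKV} from 2008.

The robust version of the question, raised by Krivelevich, Lee and Sudakov~\cite{KLS}, concerns the random subgraph $G_p$ of a dense host $G$. Joos, Lang and Sanhueza-Matamala~\cite{JLS} gave a general answer for \emph{chains}, which consist of copies of a fixed hypergraph glued together cyclically. Related results are due to Kelly, M\"uyesser and Pokrovskiy~\cite{KMP}. The main theorem of~\cite{JLS} requires $p\ge Cn^{-1/d}\log n$ under one balancedness condition and $p=\omega(n^{-1/d})$ under a stronger one. Under the stronger condition, Chen, Han and Luo~\cite{CHL}, using a result of Kelly, reached $p\ge Cn^{-1/d}$ for all bounded-degree guests that have a vertex-spread embedding.

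We prove a theorem (Theorem~\ref{thm:main}) that applies to every chain.

\smallskip
\textbf{Guest structure.} No balancedness is assumed. The bound is $p\ge Cn^{-1/m}(\log n)^{1/\sigma}$, where $m$ is the maximum $1$-density of the chain and $\sigma$ counts the edges of a certain densest subgraph.

\smallskip
\textbf{Host structure.} All hosts of~\cite{JLS} are allowed. The correct value of $\sigma$ depends on the positions of the chain that the host vertices are able to take. For the complete host, the bound is optimal for every chain.

\smallskip
\textbf{Proof techniques.} We embed most of the edges by a randomised search inside the random hypergraph. Once that hypergraph is fixed, the search still has enough randomness to give a spread distribution on the remaining edges. These edges are placed where the logarithmic loss is smallest.

\subsection*{Overview}
Section~\ref{sec:app} contains applications and Section~\ref{sec:frame} the main result. The applications and lower bounds are derived in Section~\ref{sec:appproofs}. Section~\ref{sec:main} reduces the main result to four lemmas, which are proved in Sections~\ref{sec:constr}--\ref{sec:inf}. Section~\ref{sec:concl} lists what remains open.

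\section{Applications}\label{sec:app}

\subsection*{Notation}
We write $|J|$ and $e(J)$ for the numbers of vertices and edges of a hypergraph $J$, and whp for `with high probability'. Constants in a hierarchy $x\gg y$ are chosen from left to right. Roundings are omitted where they do not matter.

For a hypergraph $F$ with at least one edge, let $m$ be the supremum of $e(J)/(|J|-1)$ over its finite subgraphs with $|J|\ge2$. A finite subgraph $J$ is \emph{critical} if $e(J)=m(|J|-1)$. Thus single vertices are critical. For a vertex $v$, put
\[
\sigma(v)=\min\{e(J)\colon J\text{ critical},\ v\in V(J),\ e(J)>0\},
\]
where $\min\emptyset=\infty$. Let $\sigma_{\min}$ and $\sigma_{\max}$ be the extreme values of $\sigma(v)$, and set
\[
p_\sigma=n^{-1/m}(\log n)^{1/\sigma},\qquad p_\infty=n^{-1/m}.
\]
We call $p^*$ a \emph{threshold} if, for some constant $C$, the property holds whp for $p\ge Cp^*$ and fails whp for $p\le p^*/C$. The obvious divisibility conditions on $n$ are always assumed.

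\subsection*{Perfect tilings}
Our first application confirms \cite[Conjecture~1.1]{JKV} and its hypergraph version.

\begin{theorem}[Perfect tilings -- random hypergraphs]\label{thm:JKV}
For every $k$-graph $F$ with an edge, $p_{\sigma_{\max}}$ is a threshold for the binomial random $k$-graph to contain a perfect $F$-tiling.
\end{theorem}

Johansson, Kahn and Vu proved this for strictly $1$-balanced $F$, for which the sharp threshold is now known~\cite{Rio,BHKMP}. Gerke and McDowell~\cite{GM} settled the graphs with $\sigma_{\max}=\infty$. See~\cite{CHMS} for a recent account. As an example outside both classes, add a vertex of degree two to $K_4$. Then $m=2$, $\sigma_{\min}=6$ and $\sigma_{\max}=8$, so the threshold is $n^{-1/2}(\log n)^{1/8}$.

Let $\delta_d(\mathsf{Til}_F)$ be the infimum of the $\delta$ for which minimum $d$-degree $\delta\binom{n-d}{k-d}$ forces a perfect $F$-tiling in all large $k$-graphs. For graphs it was determined by K\"uhn and Osthus~\cite{KO}. The next theorem was known for strictly $1$-balanced $F$~\cite{JLS,KMP}.

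\begin{theorem}[Perfect tilings -- minimum degree]\label{thm:dirac}
For every $k$-graph $F$ with an edge, $1\le d<k$ and $\mu>0$, there is $C$ such that the following holds. If an $n$-vertex $k$-graph $G$ has minimum $d$-degree at least $(\delta_d(\mathsf{Til}_F)+\mu)\binom{n-d}{k-d}$ and $p\ge Cp_{\sigma_{\min}}$, then $G_p$ whp has a perfect $F$-tiling. If $k=2$, then $p_{\sigma_{\max}}$ is a threshold for every such $G$.
\end{theorem}

\subsection*{Cycles}
Let $x,y$ be distinct vertices of a $k$-graph $F$ with an edge. An \emph{$F$-cycle} is a cyclic sequence of copies of $F$ in which $y$ of each copy is identified with $x$ of the next. Frieze~\cite{Fri} treated cliques and other strictly $1$-balanced graphs.

\begin{theorem}[Spanning $F$-cycles]\label{thm:cycles}
Let $\sigma$ be the largest of $\min\{\sigma(x),\sigma(y)\}$ and the values $\sigma(v)$ for $v\in V(F)\setminus\{x,y\}$. Then $p_\sigma$ is a threshold for the binomial random $k$-graph to contain a spanning $F$-cycle.
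\end{theorem}

\section{A framework for all chains}\label{sec:frame}

\subsection*{Links and chains}
We use the setting of~\cite{JLS}. The edges of a \emph{$k$-digraph} are $k$-tuples of distinct vertices. A \emph{$(k,\ell)$-digraph} $G$ is a $k$-digraph together with a set of $\ell$-tuples, which we call \emph{ends}. For $\ell=0$, the empty tuple is an end and is disjoint from itself. We obtain $G_p$ by keeping each $k$-edge independently with probability $p$. We write $\D_p$ for this random digraph when $G$ is complete.

A \emph{$(k,\ell,r)$-link} $L$ is a $k$-digraph on $[r+\ell]$ whose last $\ell$ vertices span no edge. We assume that $L$ has an edge. Let $H$ be the union of the translates $L+ir$, $i\in\mathbb Z$. Its vertices are called \emph{positions}. From now on, $m$, $\sigma(v)$ and $p_\sigma$ refer to $H$. For $r\mid n$, reducing $H$ modulo $n$ gives the \emph{closed $L$-chain}, and a spanning copy of it is called \emph{Hamilton}.

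For $t\equiv\ell\bmod r$, a \emph{segment} of order $t$ from an end $X$ to an end $Y$ is an embedding into $G$ of the union of the translates inside $[t]$ that starts with $X$ and finishes with $Y$. A vertex set $S$ is a \emph{bag} if $G[S]$ is Hamilton $L$-connected. This means that $S$ contains two disjoint ends, and that any two disjoint ends in $S$ are joined by a segment with vertex set $S$.

\subsection*{Main result}
Given $s_1$, we call $s$ \emph{admissible} if $s_1\le s\le4s_1$ and $s\equiv\ell\bmod r$.

\begin{theorem}[Main result]\label{thm:main}
For every $(k,\ell,r)$-link $L$ and all $s_1\ge5(r+\ell)$, $\sigma\in\mathbb N\cup\{\infty\}$, $h\in\mathbb N$ and $c>0$, there is $C$ such that the following holds. Let $G$ be an $n$-vertex $(k,\ell)$-digraph with $r\mid n$, and suppose that
\begin{enumerate}[label=\upshape(G\arabic*)]
\item\label{G1} for each admissible $s$, every $(2\ell+1)$-set lies in at least $(1-s^{-2})\binom{n-2\ell-1}{s-2\ell-1}$ bags of size $s$;
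\item\label{G2} for every vertex $x$, there is a position $v\in[h]$ with $\sigma(v)\ge\sigma$ such that at least $cn^{h-1}$ segments of order $h$ map $v$ to $x$.
\end{enumerate}
If $p\ge Cn^{-1/m}(\log n)^{1/\sigma}$, then $G_p$ whp contains a closed Hamilton $L$-chain.
\end{theorem}

Both factors in this bound are needed.

\begin{proposition}[Lower bounds]\label{prop:lower}
For all $L$, $\sigma\in\mathbb N$ and $\tau>0$, there is $c>0$ such that $G_p$ whp has no closed Hamilton $L$-chain in either of the following cases.
\begin{enumerate}[label=\upshape(\roman*)]
\item $p\le cp_\infty$.
\item $p\le cp_\sigma$, and at least $n^\tau$ vertices only ever take positions with $\sigma(v)\le\sigma$ in the closed Hamilton $L$-chains of $G$.
\end{enumerate}
\end{proposition}

Condition~\ref{G1} is exactly the assumption on the host in \cite[Theorem~3.5]{JLS}. It implies~\ref{G2} with $\sigma=\sigma_{\min}$, since every vertex lies in $\Omega(n^{s-1})$ bags and each of them is spanned by a segment. The complete host satisfies~\ref{G2} with $\sigma=\sigma_{\max}$. This gives the following.

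\begin{corollary}\label{cor:main}
Let $L$ be any link.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $G$ satisfies~\ref{G1} and $p\ge C(L,s_1)\,p_{\sigma_{\min}}$, then $G_p$ whp contains a closed Hamilton $L$-chain.
\item For the complete host, $p_{\sigma_{\max}}$ is a threshold for closed Hamilton $L$-chains.
\end{enumerate}
\end{corollary}

Part (i) contains \cite[Theorem~3.5]{JLS}. That theorem assumes $e(J)\le d|J|-\lambda$ for all finite $J\subseteq H$ with an edge, where $\lambda\ge d$. This gives $m\le d$. If $\lambda>d$, then $m<d$ or $\sigma_{\min}=\infty$. So the condition $p=\omega(n^{-1/d})$ becomes $p\ge Cn^{-1/d}$, as suggested in the conclusion of~\cite{JLS}.

The exponent does depend on the host. Orient the five-vertex example above transitively, with the vertex of degree two last. From the complete digraph, delete all arcs that enter a fixed set of $\sqrt n$ vertices. Then~\ref{G1} holds, but these vertices can only be the source of a tile. The threshold rises to $n^{-1/2}(\log n)^{1/6}$.

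\subsection*{Outline of the proof}
We grow the chain by depth-first search, in the spirit of~\cite{AKS}. A version of Riordan's coupling~\cite{Rio} lets us prescribe the distribution of each step exactly. The edges at a small linear set of positions with $\sigma(v)\ge\sigma$ are postponed. The vertices at these positions can therefore be exchanged, which allows us to absorb the leftover of the search.

We then fix the random digraphs used so far and study the distribution of the postponed edges. If $\sigma<\infty$, we make the search succeed inside a sparse random set of tokens that stand for these edges. As in~\cite{KKKMO,PSSS}, this certifies spreadness, and~\cite{FKNP} applies. A critical token corresponds to at least $\sigma$ edges, which share the loss of $\log n$. If $\sigma=\infty$, we show that overlaps are polynomially unlikely. A bounded number of fragmentation rounds then suffices, as in~\cite{KNP,EP,Spi}.

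\section{Proofs of the applications}\label{sec:appproofs}

We start with some facts about $H$. For a finite subgraph $J$ and a set of positions $A$, let
\[
f_A(J)=|V(J)\setminus A|-e(J)/m,\qquad f=f_\emptyset .
\]
Non-empty subgraphs have $f\ge1$, with equality exactly for the critical ones. We call $A$ \emph{closed} if $f_A(J)\ge0$ for every $J$ with no edge inside $A$. For instance, the vertex set $A$ of a critical subgraph $J'$ is closed, since $f_A(J)=f(J\cup J')-1$.

\begin{lemma}\label{lem:structure}
\begin{enumerate}[label=\upshape(\alph*)]
\item There is $\delta\in(0,1]$ such that all values of $f$ are multiples of $\delta$. If $\sigma_{\min}=\infty$, there are subgraphs with arbitrarily many edges on which $f$ is bounded.
\item Critical subgraphs are connected and induced. If two of them share a vertex, then their union and intersection are critical.
\item There are closed sets $A^+\supseteq(-\infty,\ell]$ and $A^-\supseteq[1,\infty)$ that differ from these half-lines in finitely many positions.
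\end{enumerate}
\end{lemma}

\begin{proof}
(a) Define a finite digraph on the subsets of $[\ell]$. Each $S\subseteq[r+\ell]$ gives an arc from $S\cap[\ell]$ to $(S-r)\cap[\ell]$, which carries $|S\cap[r]|$ vertices and $e(L[S])$ edges. Let $m_0\in\mathbb Q$ be the largest ratio of edges to vertices on a cycle. A finite induced subgraph $J\subseteq H$ gives a closed walk, so $e(J)\le m_0|J|$. Repeating an optimal cycle gives arbitrarily large $J$ with $e(J)=m_0|J|-O(1)$. Hence either $m=m_0$, or $m>m_0$ and the supremum defining $m$ is attained. In particular $m$ is rational, and both assertions follow.

(b) This follows from $f\ge1$ and $f(J\cup J')+f(J\cap J')=f(J)+f(J')$.

(c) By (a), some finite set $S$ with $[\ell]\subseteq S\subseteq[1,\infty)$ minimises $f(H[S])$. Put $A^+=(-\infty,0]\cup S$. Every edge not inside $A^+$ lies in $[1,\infty)$. For a union $J$ of such edges, we have $f(H[S\cup V(J)])\le f(H[S])+f_{A^+}(J)$, so $f_{A^+}(J)\ge0$. The argument for $A^-$ is symmetric.
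\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We regard $G_p$ as a subgraph of $\D_p$, and may assume equality in the bounds on $p$.

(i) Suppose that some critical $J$ has an edge. The chain contains $\eps n$ disjoint copies of $J$, where $\eps=\eps(L)>0$. The expected number of such families in $\D_p$ is at most $(cn)^{\eps n}/(\eps n)!=o(1)$. If there is no such $J$, then by the proof of Lemma~\ref{lem:structure}(a) the chain has a subgraph with $\Omega(n)$ edges and bounded $f$. The expected number of its copies is at most $n^{O(1)}c^{\Omega(n)}=o(1)$.

(ii) Let $U$ be the set of vertices in question. Let $X_x$ count the copies through $x$ in $\D_p$ of critical subgraphs with between $1$ and $\sigma$ edges. For small $c$ we have $\E X_x\le(\tau/4)\log n$, so Harris' inequality gives $\Prb[X_x=0]\ge n^{-\tau/3}$. Both $\one[X_x>0]$ and $X_x-\one[X_x>0]$ are increasing. By Harris' inequality again, the number of $x\in U$ with $X_x=0$ has variance at most $\sum_{x,y\in U}\operatorname{Cov}(X_x,X_y)$. Two copies $B,B'$ with a common edge satisfy $f(B\cup B')=2-f(B\cap B')\le1$, so this sum is at most $|U|(\log n)^{O(1)}$. By Chebyshev's inequality, whp some $x\in U$ has $X_x=0$. This vertex cannot be covered.
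\end{proof}

The same proof works for undirected hypergraphs. To transfer the upper bounds, give each guest edge one orientation and each host edge all $k!$ orientations. This costs a factor $k!$ in $p$.

\begin{proof}[Proof of Theorems~\ref{thm:JKV} and~\ref{thm:cycles}]
Apply Corollary~\ref{cor:main}(ii) with $L=F$. For tilings, take $\ell=0$. For cycles, take $\ell=1$ and put $x$ first and $y$ last. In the second case, $f-1$ is additive over the parts of a connected subgraph that lie in the different copies of $F$. This gives the stated values of $m$ and $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dirac}]
Take $L=F$ and $\ell=0$. For large $s$, all but an $e^{-\sqrt s}$-fraction of the $s$-sets through any vertex inherit the degree condition with $\mu/2$ in place of $\mu$ \cite[Lemma~4.9]{Lan}. Thus~\ref{G1} holds for large $s_1$, and Corollary~\ref{cor:main}(i) gives the first assertion.

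Now let $k=2$ and $\chi=\chi(F)$. Tur\'an graphs show that $\delta_1(\mathsf{Til}_F)\ge1-1/(\chi-1)$, so any $\chi-1$ vertices have at least $\mu n$ common neighbours. Hence, for every $x$, there are $\Omega(n^\chi)$ cliques $y_1\dots y_\chi$ with $y_2,\dots,y_\chi\in N(x)$. By supersaturation, for any $v\in V(F)$ there are $\Omega(n^{|F|-1})$ embeddings of $F$ that map $v$ to $x$. So~\ref{G2} holds with $\sigma_{\max}$. Proposition~\ref{prop:lower} gives the lower bound.
\end{proof}

\section{Proof of the main result}\label{sec:main}

Fix the data of Theorem~\ref{thm:main}, and let $V=V(G)$.

\subsection{Building blocks}
A family of maps into $V$ with $j$ free values is \emph{$c'$-dense} if it has at least $c'n^j$ members. It is \emph{dense} if this holds with some $c'>0$ that depends only on the data. By~\ref{G1}, the ends are dense. So are the segments of admissible order between any two disjoint ends. By concatenation, the latter holds for every fixed order $t\ge s_1$ with $t\equiv\ell\bmod r$. All objects below may be translated by multiples of $r$.

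Let $M$ be large in terms of $L$ and $\sigma$. After prolonging the segments in~\ref{G2} on both sides, we may assume that the position $v$ lies in
\[
Z=\{v\colon M<v\le h-M,\ \sigma(v)\ge\sigma\}.
\]
A \emph{gadget} consists of a position $v\in Z$ and a map $[h]\setminus\{v\}\to V$. It \emph{accepts} $x$ if mapping $v$ to $x$ gives a segment. The vertex placed at $v$ is its \emph{occupant}. After decreasing $c$, every vertex is accepted by at least a $c$-fraction of all gadgets.

Fix a large $h_0\equiv\ell\bmod r$ and a small $c_0>0$. A \emph{right stub} is a map on $A^+\cap[1,\infty)$ whose extensions to segments on $[h_0]$ are $c_0$-dense. A \emph{left stub} is defined in the same way with $A^-\cap(-\infty,\ell]$ and $(\ell-h_0,\ell]$. All but $2c_0n^{h_0}$ segments of order $h_0$ restrict to stubs of both kinds, so stubs are dense.

A \emph{terminal} consists of a segment of order $h_0$ that restricts to a left stub, followed by a segment of the least admissible order and then a right stub. Here and below, consecutive parts share an end and are otherwise disjoint. A \emph{step} from a right stub, its \emph{root}, consists of an extension of the root to a segment of order $h_0$, a \emph{middle} segment and a terminal. It has \emph{length} $t$ if its new positions are $(A^++t)\setminus A^+$. The \emph{edges of the step} are the edges of $H$ inside $A^++t$ but not inside $A^+$. They are all mapped to edges of $G$.

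Fix a large multiple $t_0$ of $r$. A \emph{short step} has length $t_0$ and contains a gadget and its occupant at a fixed place in the centre of its middle segment. We identify $Z$ with its translate to this place.

The following polynomially many families are called \emph{standard}: the ends, the terminals, the extensions of a given stub, the gadgets accepting a given vertex, and the segments of a given order in $[s_1,t_0]$ between given disjoint ends. Fix $c_1$ such that all of them are $c_1$-dense, and choose
\[
c,\,c_1,\,1/t_0\gg\alpha\gg\beta\gg\eta\gg\zeta\gg\eps\gg1/t_1\gg1/K\gg1/C\gg1/n
\]
with $r\mid t_1$. Implicit constants do not depend on $C$. Put
\[
\omega=C(\log n)^{1/\sigma},\qquad p=\omega n^{-1/m},\qquad\kappa=\lceil\log^2\omega\rceil .
\]

Let $\Gamma$ be the graph on $V$ in which $x$ and $y$ are adjacent if at least a $c^2/5$-fraction of all gadgets accept both. This is a form of reachability~\cite{LM}. The next proof uses a compactness idea from~\cite{LS}.

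\begin{lemma}\label{lem:classes}
There is a partition of $V$ into a set $V_0$ of size at most $4\alpha n/c$ and \emph{classes} $V_1,V_2,\dots$ of size at least $\beta n$, such that any two vertices of one class, equal or not, are joined by at least $\beta n^{11}$ walks of length $12$ in $\Gamma-V_0$.
\end{lemma}

\begin{proof}
By inclusion--exclusion, $\Gamma$ has no independent set of size $\lceil2/c\rceil$. Repeatedly delete vertices of degree less than $\alpha n$. The set $V_0$ of deleted vertices is $(\alpha n+1)$-colourable, so $|V_0|\le4\alpha n/c$.

Let $A$ be the adjacency matrix of $\Gamma-V_0$, and let $u_x=n^{-3/2}A^2\one_x$. Then $\|u_x\|\ge\alpha^2$. These vectors lie in the image of the unit ball under $A/n$, whose squared eigenvalues sum to at most $1$. So they can be split into $b=b(\alpha)$ cells of diameter at most $\alpha^2$. Two vertices $x,y$ of one cell are joined by $n^3\langle u_x,u_y\rangle\ge\alpha^4n^3/2$ walks of length $4$.

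Each cell with at least $\alpha^4n/b$ vertices starts a class. Every other vertex has at least $\alpha^4n^4/b$ walks of length $4$ to some cell. That cell starts a class, and we add the vertex to it. Concatenating three walks of length $4$ proves the lemma.
\end{proof}

\subsection{The procedure}
We now describe a random construction inside $G$. A vertex is \emph{fresh} if it lies outside $V_0$ and has never been used or discarded. Unless stated otherwise, objects are sampled part by part. Each part is uniform among the members of its standard family whose new vertices are fresh. A \emph{query} returns nothing with probability $1/2$, and otherwise returns a sample of the requested object.

A \emph{run} is the following depth-first search. It starts with a node at level $0$, which holds a fresh right stub. An \emph{attempt} at a node makes up to $\kappa$ queries for a step from the right stub of the node. The first step returned becomes a child, which is explored next. If no step is returned, the attempt fails. Each node has two attempts, and is \emph{abandoned} once both have failed or led to abandoned children. If the initial node is abandoned, we restart with a new one. The run outputs the steps on the path to its last node. Such a sequence of steps is a \emph{strand}.

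To \emph{join} two strands, we make one query for each $i=1,\dots,2\log_2n$, until one succeeds. Query $i$ asks for a \emph{connector} from the right stub of the $i$th last step of the first strand to the left stub of the $i$th step of the second. Everything beyond the two stubs is dropped. An ordinary connector extends both stubs and links them through $\Theta(\log^2n)$ positions, using ends and segments from standard families. It may have a \emph{prescribed} vertex of $V_0$ as the occupant of a gadget in its middle. The edges of a connector are those that meet its new positions.

\subsubsection*{Phase 1: Ports.}
Make a run of short steps with the following levels, in this order.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} There are $\log^2n$ \emph{plain} steps. The gadget and an accepted occupant are chosen uniformly among the fresh pairs.
\item There are $\eta n$ \emph{ordinary ports}, sampled in the same way.
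\item For each $j\ge1$, there are $\zeta|V_j|$ \emph{vacant ports of class $j$}. The gadget is uniform among the fresh gadgets that accept at least $c|V_j|/2$ vertices of $V_j$. The occupant is a uniform unused element of an auxiliary set $V^*$ of $n$ placeholders.
\item\label{P4} If $\sigma=\infty$, there are $5\alpha n/c$ further ports. Before the run, we inject $V_0$ into these levels uniformly at random. At the level of $z\in V_0$, the occupant is $z$ and the gadget is one that accepts $z$. The other levels are sampled as in~\ref{P1}.
\item There are another $\log^2n$ plain steps.
\end{enumerate}
Some edges of each port are \emph{postponed}. If $\sigma<\infty$, these are the edges at the position of the occupant. If $\sigma=\infty$, they are all edges that meet $Z$. All other edges of steps and connectors are \emph{immediate}.

\subsubsection*{Phase 2: Covering $V_0$.}
This phase is skipped if $\sigma=\infty$. Delete a set of at most $n/\log^{10}n$ ports, which will be specified in Section~\ref{sec:fin}. Drop the resulting strands with fewer than $10\log n$ steps. Cut the others into $4n/\log^{10}n$ strands in total, each with at least $10\log n$ steps.

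Next, make a run of short steps in which the occupant is a uniform unused vertex of $V_0$ and the gadget is one that accepts it. Stop when fewer than $n/\log^{10}n$ vertices of $V_0$ are unused. If the output has at least $10\log n$ steps, join it between two of the strands, and otherwise drop it. Finally, join all strands in a line. Each uncovered vertex of $V_0$ is prescribed for a different connector.

\subsubsection*{Phase 3: The bulk.}
Let $n_j$ be $|V_j|$ minus the number of vertices of $V_j$ and of vacant ports of class $j$ in the current structure. Then $n'=\sum_{j\ge1}n_j$ positions remain to be filled. Make a run with $(n'-\log^3n)/t_1$ levels of steps of length $t_1$. The class counts of each level are fixed in advance, such that the first $i$ levels take $it_1n_j/n'+O(1/\beta)$ vertices from $V_j$.

To sample such a step, choose the extension of the root and the terminal. Then choose a uniform set $U$ of fresh vertices with the remaining class counts. The middle segment is any segment with interior $U$, if one exists. Each attempt begins with a trial sample, and fails at once if there is no such segment. Otherwise it makes its queries, with the distribution conditioned on existence. If the attempt fails, the vertices of the trial are discarded. If it succeeds, the trial is forgotten.

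Join the output to the structure of the earlier phases. Then close the chain with a \emph{final connector} of $(1+o(1))\log^3n$ positions. Its class counts are chosen so that, for each $j$, the number of uncovered vertices of $V_j$ equals the number of vacant ports of class $j$ on the chain.

\subsubsection*{Phase 4: Absorption.}
Match the uncovered vertices of each class to its vacant ports uniformly at random. Each uncovered vertex moves into a random ordinary port, whose occupant moves into another one, and so on. The twelfth displaced occupant moves into the matched vacant port. Section~\ref{sec:constr} gives the details of this phase and of the final connector.

\subsection{Putting everything together}
Following~\cite{PSSS}, we call a random map \emph{$K/n$-vertex-spread} if any $b$ given positions take given values with probability at most $(K/n)^b$.

\begin{lemma}[Construction]\label{lem:constr}
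Whichever ports are deleted in Phase~2, the procedure whp produces a closed Hamilton $L$-chain in $G$ and has the following properties.
\begin{enumerate}[label=\upshape(C\arabic*)]
\item\label{C1} There are at most $3n$ queries. Given its roots and its occupant from $V_0$, if any, each requested object is $K/n$-vertex-spread on its other positions.
\item\label{C2} The sum of $1/u$ over the queries of the run in Phase~2 is at most $\log n$, where $u$ is the current number of unused vertices of $V_0$.
\item\label{C3} Phase~1 creates at most $2\log^2n$ nodes at each level beyond $\log n$.
\item\label{C4} Given Phases~1--3, any $b$ given vertices move into $b$ given ports with probability at most $(K/n)^b$.
\end{enumerate}
\end{lemma}

We abort the procedure as soon as one of these properties would fail.

\begin{lemma}[Exposure]\label{lem:expose}
Let $W_1,W_2,W_3$ be independent copies of $\D_p$. The procedure can be implemented so that its immediate edges are mapped into $W_1$ in Phase~1, into $W_2$ in the other runs, and into $W_3$ in the connectors.
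\end{lemma}

An \emph{outcome} is a chain that this implementation produces with positive probability, given $W_1,W_2,W_3$.

\begin{lemma}\label{lem:fin}
If $\sigma<\infty$, then whp the union of boundedly many further independent copies of $\D_p$ contains the postponed edges of some outcome.
\end{lemma}

\begin{lemma}\label{lem:inf}
The same holds if $\sigma=\infty$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By these four lemmas, whp a closed Hamilton $L$-chain of $G$ lies in the union of $b=O(1)$ independent copies of $\D_p$. This union can be coupled to lie in $\D_{bp}$, and $G\cap\D_{bp}$ is distributed as $G_{bp}$.
\end{proof}

\section{Proof of Lemma~\ref{lem:constr}}\label{sec:constr}

Each estimate below is applied up to the first time at which one of the others fails.

\subsubsection*{Step 1: The runs.}
Every attempt fails with conditional probability at most $\eps$. In Phase~3 this uses Claim~\ref{claim:bulk} below. An abandoned subtree with $b$ nodes takes $2b$ consecutive attempts, of which $b+1$ fail. By Chernoff's bound, whp every such subtree has fewer than $\log n$ nodes. At most one maximal abandoned subtree hangs from each node of the final path, which gives~\ref{C3}.

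The number of abandoned nodes is at most the number of failures. For the runs in Phases~1 and~3, this is whp at most $3\eps$ times the number of levels. In Phase~2, an attempt fails with probability $2^{-\kappa}$, which is smaller than any power of $1/\log n$. Hence at most $n/\log^{10}n$ nodes are abandoned there, and at most $3n/\log^{10}n$ vertices have to be prescribed. Each join fails with probability at most $n^{-2}$. Altogether, at most $10\eps n$ vertices are \emph{wasted}, that is, abandoned, discarded or dropped.

Whp there are at most $3n$ queries. The expected number of queries at each value of $u$ is at most $2$. So the sum in~\ref{C2} has expectation $O(\log\log n)$, and~\ref{C2} follows from Markov's inequality.

\subsubsection*{Step 2: Phases 1 and 2.}
These phases use $O(\alpha t_0n/c)$ vertices, so the fresh members of each standard family remain $c_1/2$-dense. By averaging, at least a $c/2$-fraction of all gadgets qualify for a vacant port of a given class. This gives~\ref{C1} for these phases, with a constant that depends only on $c,c_1,t_0$. By Azuma's inequality, whp at most a $\sqrt\alpha$-fraction of each class is used.

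\subsubsection*{Step 3: Phase 3.}
\begin{claim}\label{claim:bulk}
Whp the following holds throughout Phase~3.
\begin{enumerate}[label=\upshape(\roman*)]
\item The fresh members of each standard family are $\eps$-dense.
\item Let $X,Y$ be disjoint ends, and let $t\in[t_1/2,2t_1]$ with $t\equiv-\ell\bmod r$. Let $b_j$ be integers with sum $t$ and $|b_j/t-n_j/n'|\le\eps$. Then a uniform set $U$ with $b_j$ fresh vertices in each $V_j$ is the interior of a segment from $X$ to $Y$ with probability at least $1-\eps/2$.
\end{enumerate}
\end{claim}

\begin{proof}
The set of vertices removed by an attempt has exactly the distribution of a trial sample. We may therefore order the fresh vertices of each class at random when the phase begins, and let every removed set $U$ consist of the first available ones. By the definition of $n_j$ and the bound on the waste, at least $\zeta|V_j|/2$ vertices of $V_j$ are always fresh. They form a final interval of the order, apart from $O(t_0n/t_1)$ vertices taken by stubs, their extensions, terminals and connectors.

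Consider the standard families, and the families of non-bags of an admissible size through a given $(2\ell+1)$-set. Split each family according to the classes of its free vertices. By McDiarmid's inequality for random permutations, whp every part has its expected density, up to $o(1)$, inside every choice of final intervals of these lengths. This gives (i).

Now sample a vertex by choosing $j$ with probability $b_j/t$ and then a fresh vertex of $V_j$. By the last paragraph, Step~2 and~\ref{G1}, any $(2\ell+1)$-set and $s-2\ell-1$ such samples fail to form a bag with probability at most $s^{-2}+O(s\sqrt\alpha)\le1.5s^{-2}$. Up to an error of $o(1)$, the vertices of $U$ are independent. We apply McDiarmid's inequality to them, with a union bound over $O(t^{2\ell+1})$ sets. With probability at least $1-\eps/2$, for every admissible $s$, each $(2\ell+1)$-subset of $X\cup U\cup Y$ forms a bag with all but a $1.6s^{-2}$-fraction of the $(s-2\ell-1)$-subsets of $U$.

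In this case we use two perfect matchings, as in \cite[Section~6]{JLS}. By a theorem of Daykin and H\"aggkvist~\cite{DH}, a $b$-partite $b$-graph with parts of size $N$ and minimum degree at least $(1-1/(2b))N^{b-1}$ has a perfect matching. Let $s$ be the least admissible number, and write $t=s'+Ns+(N+2)(s-2\ell)$ with $s'$ admissible. Remove a bag of size $s'$ from $U$. Split the rest at random into $s$ parts of size $N$ and $s-2\ell$ parts of size $N+2$. For a typical split, the fractions of failures among partite sets stay below $2s^{-2}\le1/(2s+2)$.

The theorem partitions the first $s$ parts into $N$ bags. Span each of the $N+1$ bags by a segment, and line up these segments between $X$ and $Y$. This leaves $N+2$ gaps. Apply the theorem again to the other $s-2\ell$ parts, with the gaps as an additional part. This completes the two ends at each gap to a bag, and so fills every gap with a segment.
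\end{proof}

For the final connector, extend both stubs and place fresh ends at distances of about $t_1$. The class counts still required are proportional to the $n_j$, up to an error of $O(\log^2n+t_0\log^3n/t_1)$. Distribute them evenly over the gaps. Fill each gap using (ii), conditioned on success. In each choice of this phase, a part with $j$ new vertices has conditional probability at most $Kn^{-j}$. This completes the proof of~\ref{C1}.

\subsubsection*{Step 4: Phase 4.}
For a gadget $P$, let $Y_{12}(P)$ be the set of vertices outside $V_0$ that it accepts. Let $Y_{i-1}(P)$ be the set of vertices outside $V_0$ with at least $\beta^3n$ neighbours in $Y_i(P)$ in the graph $\Gamma$. If $P$ belongs to a vacant port of class $j$, then $V_j\subseteq Y_0(P)$. Indeed, each $x\in V_j$ has at least $c\beta^2n^{12}/2$ walks of length $12$ to $Y_{12}(P)$ by Lemma~\ref{lem:classes}, whereas a vertex outside $Y_0(P)$ has at most $12\beta^3n^{12}$.

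Let $x\in Y_{i-1}(P)$. When the first $\eta n$ ordinary ports are sampled, only $O(\eta t_0n)$ vertices have been used. So each of them accepts $x$ and has its occupant in $Y_i(P)$ with conditional probability at least $\beta^4$. By Chernoff's bound and Step~1, whp at least $\beta^4\eta n/4$ such ports lie on the closed chain, for all $P,i,x$.

Treat the uncovered vertices in turn. Suppose that $x_0$ is matched to a vacant port with gadget $P$. For $i=1,\dots,12$, move $x_{i-1}$ into a uniformly chosen ordinary port that is so far unchanged, accepts $x_{i-1}$ and has its occupant $x_i$ in $Y_i(P)$. Then move $x_{12}$ into $P$. At most $13\zeta n$ ordinary ports change, so there are always at least $\beta^4\eta n/8$ options. The result is a closed Hamilton $L$-chain.

The moves form disjoint directed paths with $13$ arcs, whose nodes are uncovered vertices and ports. Any $b$ given paths occur with probability at most $(K'/n)^{13b}$, where $K'=K'(\beta,\eta,\zeta)$. Now fix $b$ arcs, which form at most $b$ subpaths. Every completion to full paths arises by taking the subpaths in turn and prolonging each at most $12$ times, by an arc to or from a new node or another subpath. A prolongation has $O(n)$ options and contributes a factor $K'/n$. Summing over the completions gives~\ref{C4}.\qed

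\section{Proof of Lemma~\ref{lem:expose}}\label{sec:expose}

\subsection{Tests}
The argument in this subsection is an adaptive form of that of Riordan~\cite{Rio}. Let $W$ be a random set with independent elements, and write $p(B)=\Prb[B\subseteq W]$. A \emph{test} $(B,\theta)$ answers `yes' if $B\subseteq W$ and an independent coin of probability $\theta$ succeeds. Only the answer is revealed.

Consider an adaptive sequence of tests, and let $R$ be the union of the sets with answer `yes'. Given $R\subseteq W$, the negative answers are decreasing events. By Harris' inequality,
\begin{equation}\label{eq:dom}
\text{given the answers, $W$ is stochastically dominated by $R\cup W'$,}
\end{equation}
where $W'$ is an independent copy of $W$. Moreover, for every set $B$,
\begin{equation}\label{eq:test}
\Prb[B\subseteq W\mid\text{answers}]\ge p(B)\Big(1-\sum\theta'p\big(B'\setminus(B\cup R)\big)\Big),
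\end{equation}
where the sum is over the negative tests $(B',\theta')$ with $B'\cap B\neq\emptyset$. To see this, condition on $R\subseteq W$. Let $\mathcal D_1$ be the event that these tests are negative, and let $\mathcal D_0$ be the same event for the other negative tests. The left side is at least $p(B\setminus R)\,\Prb[\mathcal D_1\mid B\subseteq W,\mathcal D_0]$. Harris' inequality allows us to omit $\mathcal D_0$, and a union bound gives~\eqref{eq:test}.

Consider a query that should return each candidate $\psi$ with probability $\pi(\psi)$, where $\sum\pi\le1/2$. Suppose that $\psi$ may only be returned if a non-empty set $B_\psi$ lies in $W$. We test the candidates $\psi_1,\psi_2,\dots$ in turn and return the first success. We choose $\theta$ so that test $i$ succeeds with conditional probability exactly $\pi(\psi_i)/(1-\sum_{j<i}\pi(\psi_j))\le2\pi(\psi_i)$. Define the \emph{load} of a set $B$ as
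\[
\Lambda(B)=\sum_{\pi'}\sum_{\psi}\pi'(\psi)\,\frac{\one[B_\psi\cap B\ne\emptyset]}{p(B_\psi\cap(B\cup R))},
\]
where $\pi'$ runs over all queries so far, including the current one. Suppose that the set $B_\psi$ of each candidate has load at most $1/8$ at the time of its query. Then, by induction, the sum in~\eqref{eq:test} is at most $1/2$ and
\begin{equation}\label{eq:theta}
\theta\le4\pi(\psi)/p(B_\psi)\le1 .
\end{equation}
So the queries can be implemented with exactly the required distributions.

\subsection{Overlaps}
Let $H'\subseteq H$ be finite. Suppose that it has a bounded set $A$ of roots, which spans no edge of $H'$, and $t$ other positions. Let $\psi$ be a random injection that is fixed on $A$ and $K/n$-vertex-spread elsewhere. Total mass less than $1$ is allowed. Let $R$ be a $k$-digraph of maximum degree at most $\Delta$.

A \emph{trace} is a connected subgraph $J\subseteq H'$ with an edge, together with an embedding of $J$ into $R$ that agrees with $\psi$ on $A$. It is \emph{rooted} if $J$ meets $A$. Its \emph{weight} is
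\[
(K/n)^{|V(J)\setminus A|}p^{-e(J)}\le(K^k/\omega)^{e(J)}n^{-f_A(J)} .
\]
Let $w(\mathcal T)$ be the total weight of a set $\mathcal T$ of traces, and let $w$ be that of all traces. The components of $\psi(H')\cap R$ are vertex-disjoint traces. Summing over all families of such traces gives
\begin{equation}\label{eq:overlap}
\E\,p^{-e(\psi(H')\cap R)}\le e^{w},\qquad
\E\big[p^{-e(\psi(H')\cap R)}\one[\text{some component is in }\mathcal T]\big]\le w(\mathcal T)e^{w}.
\end{equation}
At most $(K\Delta)^j$ traces with $j$ edges contain a given position and use a given vertex of $R$. Put $\gamma=K^{k+1}\Delta/\omega$, which will always be small. Among these traces,
\begin{equation}\label{eq:weights}
\text{those with $f_A\ge z$ have total weight at most $\gamma^jn^{-z}$.}
\end{equation}
Thus the unrooted traces weigh $O(\gamma t|R|/n)$, and those that use a given vertex weigh $O(\gamma t/n)$. If $A$ is the intersection of $V(H')$ with a closed set, the rooted traces weigh $O(\gamma)$. The same holds if $A$ is a union of several such sets, provided that linking two of them takes at least $j$ edges, where $\gamma^j\le n^{-|A|-2}$. This is because $f_A\ge-|A|$.

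We also need a bound on high moments, in the style of~\cite{JOR}. Let $W$ be stochastically dominated by $R_0\cup\D_p$, and split $E(H')$ into $E_1$ and $E_2$. For a family $\mathcal F$ of injections that agree on $A$, put
\begin{equation}\label{eq:Psi}
\Psi=\sum_{\psi\in\mathcal F}n^{-t}\prod_{e\in E_1}\frac{\one[\psi(e)\in W]}p\prod_{e\in E_2}p^{-\one[\psi(e)\in R_0]}.
\end{equation}
Expand $\Psi^a$ and sum over the $a$ maps one after another, adding the edges of the earlier maps to $R_0$. This gives
\begin{equation}\label{eq:moment}
(\E\Psi^a)^{1/a}\le\max_R\sum_{\psi\in\mathcal F}n^{-t}p^{-e(\psi(H')\cap R)},
\end{equation}
where $R\supseteq R_0$ has maximum degree at most $\Delta(R_0)+a\Delta(H)$. The right side is bounded by~\eqref{eq:overlap}.

\subsection{Tokens}
If $\sigma<\infty$, we make Phase~1 satisfy an additional requirement. Let $v\in Z$. An edge $e\ni v$ is \emph{critical} if it lies in a critical subgraph. By Lemma~\ref{lem:structure}(b), there is then a smallest such subgraph $J_e$. The union $H_v$ of $\{v\}$ and all these $J_e$ is critical. It lies within $[h]$, since $M$ is large.

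A port $\psi$ with its occupant at $v$ has an \emph{edge token} $(v,e,\psi|_e)$ for every non-critical edge $e\ni v$. If $H_v$ has an edge, it also has the \emph{critical token} $(v,\psi|_{H_v})$. Let $W^*$ contain each possible token over $V\cup V^*$ independently, with probability
\[
q=\frac p{\sqrt C\log n}\quad\text{for edge tokens},\qquad q=\sqrt C\,p^{d}\omega^{-e(H_v)}\quad\text{for critical tokens},
\]
where $d$ is the number of critical edges at $v$. We require that the tokens of every port returned in Phase~1 lie in $W^*$.

\subsection{The loads}
We apply the tests separately to $W_1\cup W^*$, to $W_2$ and to $W_3$. The set $B_\psi$ consists of the images of the immediate edges, together with the tokens, if any. It remains to bound the loads.

Fix a candidate. We take traces in the digraph formed by this candidate and the objects returned earlier from the same random set. If $\sigma<\infty$, this digraph includes the postponed edges. It has bounded degree, as each node has at most two children. By~\eqref{eq:overlap}, a query contributes to the load at most $e^w$ times the weight of its traces that meet the candidate.

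\subsubsection*{Steps.}
First ignore tokens and occupants from $V_0$. Then $w=O(1/\omega)$. Each vertex lies in the roots of at most $2\kappa$ queries. So the rooted traces meeting the candidate contribute $O(\kappa/\omega)$ over all queries. The unrooted ones contribute $O(1/(\omega n))$ for each of at most $3n$ queries. The occupants from $V_0$ in~\ref{P4} lie in no immediate edge, and can indeed be ignored.

If $\sigma<\infty$, the traces $J$ that contain the position $v$ of the occupant receive the extra factors below. These are at most $\omega^{O(1)}$, with an exponent that depends only on $L$ and $\sigma$. A rooted trace that contains $v$ has at least $M/(r+\ell)$ edges, so the bounds on rooted traces remain valid. We check the unrooted ones.

In Phase~2, the extra factor is $n/u\le\log^{10}n$, and $v$ has only $u$ possible images. So still $w=O(1/\omega)$. Either $e(J)\ge\sigma$ or $f(J)\ge1+\delta$. Hence the traces of this kind that meet the candidate weigh $O(\omega^{-\sigma}/u)$. By~\ref{C2}, this sums to $O(1/C)$.

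For ports, a postponed edge counts as part of the overlap only if its token does. An edge token gives an extra factor $\sqrt C\log n$, but forces $f(J)\ge1+\delta$. These traces are negligible. A critical token gives an extra factor $\omega^{e(H_v)}/\sqrt C$. It determines the image of $H_v$, whose immediate edges are then also in the overlap. So $J\supseteq H_v$. By~\eqref{eq:weights}, these traces weigh $O(C^{-1/2})$, and those meeting the candidate weigh $O(C^{-1/2}/n)$.

Altogether, the load of a step is $O(\kappa/\omega+C^{-1/2})\le1/8$.

\subsubsection*{Connectors.}
The roots are two stubs and possibly a prescribed vertex. Each comes from a closed set, and they are at distance $\Omega(\log^2n)$. There are $O(n/\log^9n)$ queries, each for $O(\log^3n)$ positions, and the returned connectors have $O(n/\log^8n)$ vertices in total. Hence $w=O(1/\omega)$, and the unrooted traces contribute $o(1)$ to the load.

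The candidate is vertex-disjoint from the earlier connectors, so a trace that meets it lies inside it. Rooted traces therefore contribute only for the current query, and for at most $2\log_2n$ queries with the same prescribed vertex. The former contributes $O(1/\omega)$. Each of the latter contributes $O(\omega^{-\sigma}+n^{-\delta})=O(1/(C\log n))$. The load is again at most $1/8$.\qed

\section{Proof of Lemma~\ref{lem:fin}}\label{sec:fin}

\subsubsection*{Step 1: Typical ports.}
Fix $v\in Z$. Let $J_1,\dots,J_b$ be the distinct subgraphs $J_e$ with $e\ni v$, in order of increasing size, and let $I_i=\{e\ni v\colon J_e=J_i\}$. Put $F_0=\{v\}$ and $F_i=F_{i-1}\cup J_i$. Each $F_i$ is critical, its edges at $v$ are $I_1\cup\dots\cup I_i$, and $F_b=H_v$. Set
\[
d_i=e(F_i)-e(F_{i-1}),\qquad\mu_i=n^{|F_i|-|F_{i-1}|}p^{d_i-|I_i|}=\omega^{d_i}p^{-|I_i|}.
\]
A critical token thus has probability $q=\sqrt C/(\mu_1\cdots\mu_b)$.

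An embedding of $H_v-v$ into $W_1$ is \emph{typical} if, for each $i$, its restriction to $F_{i-1}-v$ has at most $4\mu_i$ extensions to an embedding of $F_i-v$ into $W_1$. We use the same word for the corresponding ports and critical tokens.

Condition on the answers of Phase~1, and fix a port and an index $i$. The number of extensions divided by $\mu_i$ has the form~\eqref{eq:Psi}, and $V(F_{i-1})$ is closed. Apply~\eqref{eq:dom} and~\eqref{eq:moment} with $a=\lfloor\sqrt\omega\rfloor$. Then $\gamma=O(\omega^{-1/2})$, so the $a$th moment is at most $2^a$. Hence the port is atypical with probability at most $b2^{-a}$. Whp at most $n/\log^{10}n$ ports are atypical. These are the ports that we delete in Phase~2, and we abort if there are more.

Next apply~\eqref{eq:moment} with $a=4$ and a single root. This shows that whp, for all $i$ and $y\in V$,
\begin{equation}\label{eq:share}
\text{at most $\mu_1\cdots\mu_i\,n^{-1/2}$ embeddings of $F_i-v$ into $W_1$ use $y$.}
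\end{equation}

\subsubsection*{Step 2: Spreadness.}
Whp $W_1,W_2,W_3$ satisfy~\eqref{eq:share} and let the procedure succeed with conditional probability at least $1/2$. Fix such digraphs. Let $S$ be the set of tokens of the ports of the final chain, with their final occupants.

Let $T$ be a set of tokens, and let $q(T)$ be the product of their probabilities. Each token names an occupant. Suppose that $T\subseteq S$, and that $j$ of these occupants moved in Phase~4. In every token, replace a moved occupant by the previous occupant of its new port. This gives a set $T'\subseteq W^*$ with $q(T')=q(T)$. There are at most $2^{|T|}$ choices for the moved occupants and $(2n)^j$ choices for their predecessors. Given Phases~1--3, the predecessors determine the ports. By~\ref{C4}, the required moves occur with probability at most $(K/n)^j$. Hence
\[
\Prb[T\subseteq S\mid\text{success}]\le(8K)^{|T|}q(T).
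\]

We use the following theorem of Frankston, Kahn, Narayanan and Park~\cite{FKNP}, in the form of \cite[Theorem~1.2]{PSSS}. Suppose that a random subset $S$ of a set $X$ satisfies $\Prb[T\subseteq S]\le\rho^{|T|}$ for all $T$. Then, for an absolute constant $K_0$, a binomial subset of $X$ of density $K_0\rho\log|X|$ contains a possible value of $S$ whp as $|X|\to\infty$.

To apply it, replace each token by $\lceil q/q_{\min}\rceil$ copies and let $S$ use a uniformly chosen one, where $q_{\min}$ is the least token probability. The new ground set has polynomial size. We conclude that if tokens are sampled independently with probabilities at least $K^2q\log n$, then whp the sample contains all tokens of some outcome. Only edge tokens and typical critical tokens over $V$ matter here.

\subsubsection*{Step 3: From tokens to edges.}
We generate such a sample so that the postponed edges of its tokens lie in further copies of $\D_p$. For edge tokens we use one copy for each pair $(v,e)$, which suffices as $K^2q\log n\le p$.

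For critical tokens, fix $v$. For each $z\in V$, start a Poisson number of \emph{samples}, with mean $C^{2/3}\log n$. Initially each of them is the map $v\mapsto z$. In stage $i=1,\dots,b$, we take a new copy $W^i$ of $\D_p$ and extend the samples from $F_{i-1}$ to $F_i$. If the restriction of a sample to $F_{i-1}-v$ has more than $4\mu_i$ extensions to $F_i-v$ in $W_1$, the sample dies. Otherwise it makes a query that returns each extension avoiding $z$ with probability $1/(8\mu_i)$, and that requires the image of $I_i$ to lie in $W^i$. It dies if nothing is returned. Should a load exceed $1/8$, we answer the remaining queries with the same distributions but without regard to $W^i$.

By Poisson splitting, the typical critical tokens appear independently, each with probability
\[
1-\exp\Big(-\frac{C^{2/3}\log n}{8^b\mu_1\cdots\mu_b}\Big)\ge K^2q\log n .
\]
It remains to show that whp no load exceeds $1/8$.

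Whp every $z$ has at most $2C^{2/3}\log n$ samples. By~\eqref{eq:share}, the number of them that use a given $y\ne z$ after a given stage is Poisson with mean at most $C^{2/3}n^{-1/2}\log n$. So whp it is at most $5$, for all $y$ and $z$.

Consider stage $i$ and an embedding $\chi$ of $J_i$. Each sample has at most one candidate that extends $\chi$. If $J_i$ meets $F_{i-1}$ only in $v$, then $d_i=e(J_i)\ge\sigma$. Otherwise at most $5$ samples are compatible with $\chi$. In both cases, the candidates that extend $\chi$ have total probability at most $C^{-1/3}p^{|I_i|}$, summed over all queries.

Let $\overline W=W_1\cup W^1\cup\dots\cup W^b$, and let $W'$ be another copy of $\D_p$. For a possible image $B$ of $I_i$, let $N_B$ count the embeddings of $J_i$ into $\overline W\cup W'\cup B$ that map some edge of $I_i$ into $B$. Up to the first large load, all returned edges lie in $\overline W$. Therefore
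\begin{equation}\label{eq:NB}
\Lambda(B)\le C^{-1/3}\,\E[N_B\mid\overline W].
\end{equation}

We bound $N_B$ by the usual argument for rigid extensions~\cite{SS}. Let $a$ be large in terms of $L$. If $N_B>K$, the sunflower lemma gives $a$ embeddings that agree on a proper subset $Q\subset V(J_i)$ containing an edge $e\in I_i$, and whose images are otherwise disjoint from each other and from $V(B)$. Since $J_i=J_e$ is minimal, $f(J_i[Q])\ge1+\delta$. The expected number of such systems is thus at most $n^{|Q|-a\delta+o(1)}$. Both $N_B$ and the number of sets $B$ are at most $n^{|J_i|}$. By Markov's inequality, whp $\E[N_B\mid\overline W]\le K+1$ for all $B$. By~\eqref{eq:NB}, all loads are then at most $1/8$.\qed

\section{Proof of Lemma~\ref{lem:inf}}\label{sec:inf}

Here $\omega=C$, and no critical subgraph contains a postponed edge. Let $\phi$ be the final chain, with positions numbered as in Phase~1. Let $S$ be the image of its postponed edges. Put
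\[
\xi=\delta/20,\qquad g=\Big\lfloor\frac{\xi\log n}{t_0\log(K^3\kappa)}\Big\rfloor .
\]
Then $(K^3\kappa)^{gt_0}\le n^\xi$. Since $\kappa=\lceil\log^2C\rceil$, for bounded $\Delta$ we can make $\gamma^{g/2}$ smaller than any given power of $1/n$ by choosing $C$ large.

\subsubsection*{Step 1: Windows.}
Split the levels of Phase~1 into \emph{blocks} of $g$ consecutive levels. The block at $x$ consists of the positions $(A^++x+gt_0)\setminus(A^++x)$. We define four kinds of \emph{windows} at $x$.
\begin{itemize}
\item A \emph{single} window is the block, with the preceding right stub as roots.
\item A \emph{double} window is the block and the next one, with the same roots.
\item An \emph{initial} window is $(A^-+x)\cap(A^++x+gt_0)$, without roots.
\item A \emph{buffer} is a single window in which the positions in $A^-+x+gt_0$ are also roots, and from which the positions $Z$ of the ports are removed.
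\end{itemize}
A window carries the edges of $H$ inside it, except those inside the root set. Given a window and an injection of its roots, define
\[
\Psi=\sum_\psi n^{-t}\prod_{e\text{ immediate}}\frac{\one[\psi(e)\in W_1]}p\prod_{e\text{ postponed}}p^{-\one[\psi(e)\in S]},
\]
where $\psi$ runs over the injective extensions to the $t$ other positions. For $e\in S$, let $\Psi_e$ be the part of the sum in which a postponed edge of the last block is mapped to $e$. We claim that whp, for all windows, root images and $e\in S$,
\begin{equation}\label{eq:windows}
\begin{aligned}
\Psi&\le n^{\xi}&&\text{for single windows and buffers},\\
\Psi_e&\le n^{-1-\delta+\xi}&&\text{for initial and double windows}.
\end{aligned}
\end{equation}

Condition on all answers and all choices of the procedure. Let $R_0$ consist of $S$ and the immediate edges returned in Phase~1. We use~\eqref{eq:dom} and~\eqref{eq:moment} with a large constant $a=a(L)$. The total weight of the traces is $O(\gamma gt_0)\le g$, and $e^g\le n^{\xi/4}$. Consider a trace that maps a postponed edge of the last block to $e$. If it is unrooted, it has $f\ge1+\delta$. If it is rooted, it has at least $g/2$ edges. By~\eqref{eq:weights}, such traces weigh $O(gn^{-1-\delta})$ in total. So each bound in~\eqref{eq:windows} fails with probability at most $n^{-a\xi/2}$. A union bound proves the claim.

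Whp $W_1,W_2,W_3$ are such that, with conditional probability at least $1/2$, the procedure succeeds and satisfies~\eqref{eq:windows}. Fix such digraphs, and let $\nu$ be the distribution of $S$ given this event. The bound for buffers does not involve $S$, so it holds for our $W_1$.

\subsubsection*{Step 2: A pointwise bound.}
Consider intervals of blocks that contain ports, such that no two intervals overlap or are adjacent. Suppose that interval $j$ starts at $x_j$ and has $b_j$ blocks. Put $U_j=(A^-+x_j)\cap(A^++x_j+b_jgt_0)$. We claim that, for any maps $\psi_j$ on $U_j$,
\begin{equation}\label{eq:point}
\Prb[\text{success, and $\phi$ extends all }\psi_j]\le\prod_j\Big(2\log^2n\cdot n^{\xi(b_j+2)}\,n^{-|U_j|}\prod_{\substack{e\subseteq U_j\\ \text{immediate}}}\frac{\one[\psi_j(e)\in W_1]}p\Big).
\end{equation}

Generate the coins of Phase~1 from independent uniform variables. There is one variable for each potential node, each of its $2\kappa$ queries and each candidate. A potential node is named by the number of restarts and the sequence of attempts leading to it. Consider a candidate with $t$ sampled positions and $t'$ immediate edges. By~\eqref{eq:theta} and~\ref{C1}, it can be returned only if these edges lie in $W_1$ and its variable is at most $4(K/n)^tp^{-t'}$. Call it \emph{available} in this case.

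Condition on the injection in~\ref{P4}. We take a union bound over the positions in $\bigcup U_j$ whose occupants change in Phase~4, and over their previous occupants. This specifies what Phase~1 must place on each $U_j$. For each $j$, we also choose the node of the final path at which the block before interval $j$ begins. We specify it by its rank in the order of creation at its level. By~\ref{C3}, there are at most $2\log^2n$ choices.

Below this node there must be a path of available candidates, through $b_j+1$ blocks, with the specified values on $U_j$. The variables at and below the node are independent of the history up to its creation and of the variables relevant to the earlier intervals. So the first moment bounds for these paths multiply over $j$.

In such a bound, each step contributes $8\kappa|Z|$, each sampled position $K/n$, and each immediate edge $\one[\psi(e)\in W_1]/p$. The sum over the positions before $U_j$ is bounded by a buffer sum, which is at most $n^\xi$, together with a factor $2K$ for each position. This bound does not depend on the node or on the injection. A position of $U_j$ whose occupant changes contributes at most $2n\cdot(K/n)\cdot(K/n)$ in total, by~\ref{C4}. A position of $U_j$ with value in $V_0$ contributes $K/n$ when we average over the injection. The constants amount to at most $(K^3\kappa)^{gt_0}\le n^\xi$ for each block. This proves~\eqref{eq:point}.

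\subsubsection*{Step 3: Overlaps are rare.}
Let $T\subseteq S$ for some $S$ in the support of $\nu$, and let $S'\sim\nu$. Call a block \emph{hit} if one of its postponed edges is mapped into $T$ by the chain of $S'$. Apply~\eqref{eq:point} to the maximal intervals of hit blocks. Split each $U_j$ into an initial window, some double windows and at most one single window. Multiply by $p^{-|S'\cap T|}$ and sum over $\psi_j$ from right to left, using~\eqref{eq:windows} for the set $S$. The intervals that start at a given block contribute at most
\[
2\log^2n\cdot n^{2\xi}\cdot|T|n^{-1-\delta+2\xi}\cdot\sum_{i\ge0}\big(|T|n^{-1-\delta+3\xi}\big)^i\cdot(1+n^{2\xi})\le|T|n^{-1-\delta/2},
\]
since $|T|=O(n)$. There are at most $n$ blocks, so
\begin{equation}\label{eq:strong}
\E\big[p^{-|S'\cap T|}\one[S'\cap T\ne\emptyset]\big]\le2\big(\exp(|T|n^{-\delta/2})-1\big).
\end{equation}

\subsubsection*{Step 4: Fragmentation.}
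We follow the strategy of~\cite{KNP}, using the planting argument of Mossel, Niles-Weed, Sun and Zadik~\cite{MNSZ}. We expose copies of $\D_{2p}$ one at a time, and maintain a random pair $T\subseteq S$ and a number $\tau$ such that
\begin{itemize}
\item $|T|\le\tau$;
\item the distribution of $S$ is at most a constant multiple of $\nu$;
\item $T$ and the copies exposed so far together contain a member of the support of $\nu$.
\end{itemize}
Initially $T=S\sim\nu$ and $\tau=O(n)$.

Put $j=\tau n^{-\delta/4}$ if $\tau>n^{\delta/3}$, and $j=1$ otherwise. Let $T''$ be an independent copy of $T$. In both cases,~\eqref{eq:strong} gives
\[
\E\big[(2p)^{-|T\cap T''|}\one[|T\cap T''|\ge j]\big]\le\lambda^2\qquad\text{for some }0<\lambda=o(1).
\]
Let $W$ be a new copy of $\D_{2p}$, and let $Y=T\cup W$. Draw $T'$ from the conditional distribution of $T$ given $Y$. The density of $Y$ with respect to $\D_{2p}$ is
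\[
\rho(Y)=\E_{T''}\big[(2p)^{-|T''|}\one[T''\subseteq Y]\big],
\]
so $\Prb[\rho(Y)\le\lambda]\le\lambda$. If $\rho(Y)>\lambda$, then $T'$ equals a given set $Q$ with probability at most $\lambda^{-1}\Prb[T''=Q](2p)^{-|Q|}\one[Q\subseteq Y]$. Averaging over $W$ and $T$ gives $\Prb[|T\cap T'|\ge j]\le2\lambda$.

Hence whp $W$ is such that $|T\cap T'|<j$ with conditional probability at least $1/2$. Fix such a $W$, condition on this event, and replace $T$ by $T\cap T'$. The pair $(S,T)$ was independent of $W$, so the distribution of $S$ at most doubles. The third property persists because $T'\subseteq(T\cap T')\cup W$. After $O(1/\delta)$ rounds, $T$ is empty. Each copy of $\D_{2p}$ can be coupled inside the union of three copies of $\D_p$, so the lemma follows.\qed

\section{Conclusion}\label{sec:concl}

We have determined the threshold of every chain in the complete host, and in every host for which Theorem~\ref{thm:main} and Proposition~\ref{prop:lower} apply with the same $\sigma$. Some hosts lie between the two statements. For example, there may be only $n^{o(1)}$ restricted vertices, or a vertex may take a good position in a positive but vanishing proportion of segments. For such hosts the upper bound still holds with a smaller $\sigma$, but we do not claim that it is optimal.

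Our constants are large, and sharp thresholds remain open in this generality. In particular, we have not addressed the stopping time version of Theorem~\ref{thm:JKV} raised in~\cite{JKV}. It would also be interesting to extend Theorem~\ref{thm:main} to bounded-degree guests without a linear structure, for which the depth-first search would need a replacement.

\end{document}
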